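\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\bd}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ls}{\lesssim}
\newcommand{\Ip}{\operatorname{Im}}

\begin{document}

\title{Global existence and asymptotic behavior for quasilinear wave
equations in three-dimensional periodically layered media}
\author{Claude}
\date{Autonomous unpublished manuscript}
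\maketitle

\begin{abstract}
For quadratic quasilinear wave equations in a smooth, periodically layered
three-dimensional medium with nonconstant impedance and constant wave speed
along the layers, we prove global existence, decay, and scattering of small
solutions, assuming a null condition only in the directions parallel to the
layers. The result covers genuinely nonlinear equations whose small solutions
break down in a homogeneous medium. For a model of layered elasticity, we find
that small-data global existence holds if and only if the impedance is
nonconstant, however weak its variation.
\end{abstract}

\section{Introduction}\label{intro}

Quasilinear wave equations in a homogeneous three-dimensional medium typically
form singularities, even from arbitrarily small smooth data
\cite{J,Si,Ch2,KWYY}. The classical way to rule this out is the null condition
of Klainerman and Christodoulou \cite{K2,Ch1}, which excludes genuine
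nonlinearity. In this paper we ask whether breakdown can instead be prevented
by a periodic microstructure in the medium. We treat layered media in which
the wave speed along the layers is constant, and show that \emph{if the
impedance varies at all, then the null condition is needed only on the circle
of directions parallel to the layers}. In particular, for
\begin{equation}\label{model}
\rho(y)(u_{tt}-\Delta_xu)=\pd_y\big(a(y)u_y+b(y)u_y^2\big),
\qquad (x,y)\in\R^2\times\R,
\end{equation}
with $\rho$, $a$, $b$ smooth, positive and periodic, \emph{all sufficiently
small localized data generate global smooth solutions if and only if $\rho a$
is nonconstant}.

It has long been known that a periodic medium disperses long waves \cite{SS}.
LeVeque and Yong \cite{LY} found numerically that in one-dimensional layered
elasticity this dispersion can balance nonlinear steepening, and Ketcheson and
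LeVeque \cite{KL} detected no shocks for small data and large impedance
contrast, even over very long times. Quezada de Luna and Ketcheson \cite{QK}
observed a similar suppression for localized two-dimensional waves in media
with uniform sound speed and variable impedance; see also \cite{KQ}. Simpson
and Weinstein \cite[Question 1]{SW} asked, in the one-dimensional setting,
whether band dispersion suffices to arrest shock formation for a suitable class
of data. Our results answer the three-dimensional form of this question, for
small data and for the media described above.

The closest rigorous results that we know of concern other geometries. These
include waveguides \cite{MSS} and the product spaces $\R^d\times\mathbb T$
\cite{HS,HTY1,HTY2}, where Hou, Tao and Yin impose a ``partial null condition''
similar in form to ours. There, all transverse modes but one are massive. On
hyperbolic space, Dai and Wang \cite{DW} obtain global solutions with no null
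condition. We know of no earlier global existence theorem for quadratic
equations violating the null condition in a periodic medium filling $\R^3$.

Our main results are Theorems \ref{t:global}, \ref{t:scatter} and
\ref{t:blowup}. The difficulty is that layering destroys the scaling symmetry,
along with every continuous symmetry involving $y$, while the transverse
spectrum still reaches zero. The Lorentz symmetries along the layers survive.
Used with the hyperboloidal method of Klainerman \cite{K1} (see also
\cite{H,LM}), they give decay at the rate $t^{-1}$, which just fails to be
integrable. We gain the missing power by restricting the solution to rays
$x/t=\mathrm{const}$, along which it solves a forced one-dimensional wave
equation with periodic coefficients. This equation disperses exactly when the
impedance is nonconstant. Variable speed along the layers, and the
one-dimensional problem itself, are not treated here.

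\section{Preliminaries}\label{prelim}

We study the scalar equation
\begin{equation}\label{eq}
\rho(y)(u_{tt}-\Delta_xu)-(a(y)u_y)_y
=\cN:=h^{\mu\nu}(y,\pd u)\pd_\mu\pd_\nu u+f(y,\pd u),
\end{equation}
with data $(u,u_t)|_{t=0}=(u_0,u_1)$. Here
$(x_0,x_1,x_2,x_3)=(t,x,y)$, $\pd=(\pd_0,\dots,\pd_3)$, and repeated Greek
indices are summed from $0$ to $3$. The index $i$ takes the values $1,2$.

We say that a tensor $Q^{\mu\nu}(y)$ or $Q^{\mu\nu\lambda}(y)$ with smooth
periodic entries is \emph{null along the layers} if, for each $y$, the
polynomial $Q(\xi,\xi)$, respectively $Q(\xi,\xi,\xi)$, vanishes on
$$
\cC:=\{\xi\in\R^4:\ \xi_3=0,\ \xi_0^2=\xi_1^2+\xi_2^2\}.
$$
Our hypotheses are the following.

\medskip
(H0) The functions $\rho>0$, $a>0$, $h^{\mu\nu}=h^{\nu\mu}$ and $f$ are smooth
and have a common period in $y$, and as $q\to0$ in $\R^4$,
$$
h^{\mu\nu}(y,q)=h^{\mu\nu\lambda}(y)q_\lambda+O(|q|^2),\qquad
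f(y,q)=f^{\mu\nu}(y)q_\mu q_\nu+O(|q|^3).
$$

(H1) The impedance $Z:=\sqrt{\rho a}$ is not constant.

\medskip
(H2) The tensors $h^{\mu\nu\lambda}$, $f^{\mu\nu}$ and $\pd_yh^{3\mu\nu}$ are
null along the layers.

\begin{example}\label{ex}
If $\cN$ does not depend on $y$, then (H2) is the usual null condition
restricted to $\xi_3=0$. It permits every quadratic term containing a
$y$-derivative, such as $u_y^2$, $u_tu_y$, $u_yu_{tt}$ or $u_tu_{yy}$.
It also holds for $\rho(u_{tt}-\Delta_xu)=\pd_y\sigma(y,u_y)$ with any smooth
periodic stress $\sigma(y,q)=a(y)q+O(q^2)$. The case $\rho=a$ is an isotropic
medium with unit sound speed and variable impedance.
\end{example}

Let $J=\sqrt{\rho/a}$. Take $\int J\,dy$ as a new variable in place of $y$,
divide \eqref{eq} by $J$, and rescale all variables so that the period is one.
Up to constants, this divides the components of $h^{\mu\nu\lambda}$ and
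$f^{\mu\nu}$ with no index $3$ by $J$, and leaves $h^{3\mu\nu}$ unchanged for
$\mu,\nu\ne3$. Hence (H0)--(H2) are preserved, and we may assume that
$\rho=a=Z$. The equation becomes
\begin{equation}\label{P}
Pu:=Z(\Box+H)u=\cN,\qquad
\Box:=\pd_t^2-\Delta_x,\quad H:=-Z^{-1}\pd_yZ\pd_y.
\end{equation}

We use three standard facts about quasilinear wave equations
\cite[Ch.~6]{H}, \cite[Ch.~2]{M}. First, every $C^2$ solution of \eqref{P}
satisfies $|\Box u-u_{yy}|\le C|\pd u|$ on compact sets, so its support spreads
with speed at most one. Second, data in $H^\infty=\bigcap_sH^s$ that are small
in $H^{11}\times H^{10}$ generate a unique $H^\infty$ solution on any
prescribed bounded time interval, and the derivatives of order at most $11$
are bounded in $L^2$ on spacelike slices by a multiple of that norm. Third, an
$H^\infty$ solution supported in a bounded range of $(t,x)$ continues past a
leaf of a smooth foliation, provided that up to that leaf $\pd u$ and
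$\pd^2u$ are bounded, the equation is uniformly hyperbolic, and the leaves are
uniformly spacelike.

We write $X\ls Y$ for $X\le CY$, where $C$ depends only on the equation and on
the radius $R$ of the support of the data.

\section{Bloch decomposition and the dispersion relation}\label{bloch}

The operator $H$ is nonnegative and self-adjoint on $L^2(\R,Z\,dy)$. We recall
its Floquet theory \cite{E}. For $k\in[-\pi,\pi]$, let
$\omega_1(k)^2\le\omega_2(k)^2\le\cdots$, with $\omega_n\ge0$, be the
eigenvalues of $e^{-iky}He^{iky}$ on $1$-periodic functions. Let
$\varphi_n(k,\cdot)$ be orthonormal eigenfunctions, measurable in $k$. Every
$g\in L^2$ has a Bloch expansion
\begin{equation}\label{iso}
g(y)=\sum_n\int_{-\pi}^{\pi}e^{iky}\varphi_n(k,y)g_n(k)\,dk,\qquad
\|g\|_{L^2(Zdy)}^2=2\pi\sum_n\|g_n\|_{L^2(k)}^2 .
\end{equation}
Comparing Rayleigh quotients with those for $Z\equiv1$ gives
\begin{equation}\label{weyl}
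n-1\ls\omega_n(k)\ls n.
\end{equation}

Let $d(\omega)$ be half the trace of the monodromy matrix of
$H\varphi=\omega^2\varphi$. It is entire, and $d(\omega)\in[-1,1]$ exactly when
$\omega^2\in\sigma(H)$. Each $\omega_n$ is even in $k$ and maps $(0,\pi)$
diffeomorphically onto an open interval $I_n$, with $d(\omega_n(k))=\cos k$.
The vector $W=\sqrt Z(\varphi,\varphi'/\omega)$ satisfies
$$
W'=\omega\begin{pmatrix}0&1\\-1&0\end{pmatrix}W
+\frac{Z'}{2Z}\begin{pmatrix}1&0\\0&-1\end{pmatrix}W .
$$
The first matrix is skew, so Gronwall's inequality applied to $W$ and
$\pd_\omega W$ gives
\begin{equation}\label{dprime}
\sup_{\omega\in\R}|d'(\omega)|<\infty .
\end{equation}

Hypothesis (H1) enters the existence proof only through the next lemma. The
representation on which it rests is classical \cite{MO}, and was used to study
linear dispersion by Korotyaev \cite{Ko} and Cuccagna \cite{Cu}.

\begin{lemma}\label{l:convex}
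Assume (H0)--(H1). On $I_n$, the inverse of $\omega_n$ has the form
$k=\pm\kappa(\omega)+\mathrm{const}$, where $\kappa'>0$ and
$\kappa'''\ge cn^{-4}$, with $c>0$ independent of $n$.
\end{lemma}

\begin{proof}
If $\Ip\omega>0$, then $\omega^2\notin[0,\infty)$, so
$z+z^{-1}=2d(\omega)$ has exactly one root with $|z|<1$. Write it as
$z=e^{i\kappa(\omega)}$, with $\kappa$ analytic in the upper half-plane. Then
$\Ip\kappa>0$, and $\Ip\kappa$ extends continuously to $\R$ with values
$\gamma(s)=\cosh^{-1}\max\{1,|d(s)|\}$. The Nevanlinna representation gives
$$
\kappa(\omega)=c_0+c_1\omega+\frac1\pi\int_\R
\Big(\frac1{s-\omega}-\frac s{1+s^2}\Big)\gamma(s)\,ds,
\qquad c_0\in\R,\quad c_1\ge0 .
$$
As $\gamma$ vanishes on $I_n$, the function $\kappa$ is real-analytic there,
$\cos\kappa=d$, and
$$
\kappa'=c_1+\frac1\pi\int\frac{\gamma(s)\,ds}{(s-\omega)^2},\qquad
\kappa'''=\frac6\pi\int\frac{\gamma(s)\,ds}{(s-\omega)^4}.
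$$
By \eqref{weyl}, it remains to show that $\gamma\not\equiv0$. Otherwise
$\sigma(H)=[0,\infty)$. Now $H$ is unitarily equivalent to
$-\pd_y^2+(\sqrt Z)''/\sqrt Z$, and Borg's theorem \cite{B} states that a real
periodic potential whose spectrum is a half-line is constant. The constant is
$\inf\sigma(H)=0$. Thus $\sqrt Z$ is affine and periodic, contrary to (H1).
\end{proof}

\begin{proposition}\label{p:kernel}
Under (H0)--(H1), the kernel
$K_n(s,y):=\int_{-\pi}^{\pi}e^{i(s\omega_n(k)+ky)}dk$ satisfies
$$
\sup_y|K_n(s,y)|\ls n^{4/3}|s|^{-1/12}.
$$
\end{proposition}

\begin{proof}
We may assume $|s|\ge1$. By Lemma \ref{l:convex}, it suffices to bound
$$
\int_{I_n}e^{i(s\omega+y\kappa(\omega))}\kappa'(\omega)\,d\omega
$$
for all real $y$. Let $M=|s|^{1/6}$. Since $\kappa'$ is convex and has integral
$\pi$ over $I_n$, the set $\{\kappa'>M\}$ consists of at most two intervals, of
length at most $\pi/M$. By \eqref{dprime}, $\cos k$ varies by $O(M^{-1})$ on
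each of them, so $k$ varies by $O(M^{-1/2})$. They therefore contribute
$O(|s|^{-1/12})$.

On the interval $\{\kappa'\le M\}$, the amplitude $\kappa'$ has supremum and
total variation at most $2M$. We apply van der Corput's lemma
\cite[Ch.~VIII]{St}. If $|y|\le|s|/(2M)$, the derivative of the phase has
modulus at least $|s|/2$ and is monotone on each of two subintervals, so the
contribution is $O(M/|s|)$. If $|y|\ge|s|/(2M)$, the third derivative has
modulus at least $cn^{-4}|s|/(2M)$, so the contribution is
$O(n^{4/3}M^{4/3}|s|^{-1/3})=O(n^{4/3}|s|^{-1/9})$.
\end{proof}

\section{Linear estimates across the layers}\label{linear}

All norms in this section are taken in $y\in\R$. Let $A=\sqrt H$ and
$\cR=\pd_yA^{-1}$, which extends to an isometry of $L^2(Z\,dy)$. For an integer
$\Lambda\ge1$, let $\Pi$ be the projection onto the bands $n\le\Lambda$ in
\eqref{iso}.

\subsection{High-frequency bounds}

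Let $W=(1-\Pi)V$. By \eqref{weyl},
$\|W_y\|_{L^2}\ls\Lambda^{-1}\|HV\|_{L^2}$, while $(ZW_y)_y=-ZHW$. The
inequality $\|\phi\|_{L^\infty}^2\le2\|\phi\|_{L^2}\|\phi'\|_{L^2}$ gives
\begin{equation}\label{high}
\|\pd_y(1-\Pi)V\|_{L^\infty}\ls\Lambda^{-1/2}\|HV\|_{L^2}.
\end{equation}

\subsection{Low-frequency bounds}

As in the work of Oh and Zumbrun \cite{OZ} on viscous periodic waves, we use
the isometry \eqref{iso} in place of any regularity of the eigenfunctions in
the Bloch frequency.

\begin{proposition}\label{p:low}
Under (H0)--(H1), for $T\ge1$,
$$
\frac1T\int_0^T\|\cR e^{\pm isA}\Pi g\|_{L^\infty}\,ds
\ls\Lambda^{5/2}T^{-1/24}\|g\|_{L^2}.
$$
\end{proposition}

\begin{proof}
Let $S_n\phi(s,y)=\int_{-\pi}^\pi e^{i(\pm s\omega_n+ky)}\phi(k)\,dk$ for
$0\le s\le T$. Then $S_nS_n^*$ is convolution with $K_n(\pm s,y)$. By
Proposition \ref{p:kernel} and Young's inequality, it maps $L^2_sL^1_y$ to
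$L^2_sL^\infty_y$ with norm $O(n^{4/3}T^{11/12})$. Hence
\begin{equation}\label{Sn}
\frac1T\int_0^T\|S_n\phi(s)\|_{L^\infty}ds\ls n^{2/3}T^{-1/24}\|\phi\|_{L^2(k)}.
\end{equation}
For $k\neq0$, set $\psi_n=\omega_n^{-1}(\pd_y+ik)\varphi_n$. Then
$\int_0^1Z|\psi_n|^2dy=1$ and $(\pd_y+ik)(Z\psi_n)=-\omega_nZ\varphi_n$. Thus
the Fourier coefficients of $\psi_n$ satisfy
$\sum_l(1+l^2)|\psi_{nl}(k)|^2\ls n^2$, uniformly in $k$. We have
$$
\cR e^{\pm isA}\Pi g=\sum_{n\le\Lambda}\sum_{l\in\mathbb Z}
e^{2\pi ily}S_n(\psi_{nl}g_n),
\qquad
\sum_l\|\psi_{nl}g_n\|_{L^2(k)}\ls n\|g_n\|_{L^2(k)},
$$
the last by Cauchy--Schwarz in $l$. The claim follows from \eqref{Sn}, since
$\sum_{n\le\Lambda}n^{5/3}\|g_n\|_{L^2(k)}\ls\Lambda^{5/2}\|g\|_{L^2}$ by
\eqref{iso}.
\end{proof}

\subsection{Averaged decay}

\begin{corollary}\label{c:1d}
Assume (H0)--(H1). Let $T\ge1$, and let $V\in C^2([T,2T];H^2(\R))$ solve
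$V_{\tau\tau}+HV=G$. Then
$$
\frac1T\int_T^{2T}\|V_y\|_{L^\infty}d\tau\ls T^{-1/144}
\Big(\sup_{[T,2T]}\|(V_\tau,V_y,HV)\|_{L^2}+\int_T^{2T}\|G\|_{L^2}d\tau\Big).
$$
\end{corollary}

\begin{proof}
We have $\pd_y\Pi V=\cR\Pi AV$, and
$$
AV(\tau)=\cos((\tau-T)A)AV(T)+\sin((\tau-T)A)V_\tau(T)
+\int_T^\tau\sin((\tau-s)A)G(s)\,ds .
$$
Apply Proposition \ref{p:low} to each term, use \eqref{high} for $(1-\Pi)V$,
and take $\Lambda=\lceil T^{1/72}\rceil$.
\end{proof}

\section{Hyperboloids and the null structure}\label{hyp}

Suppose that the data vanish for $|x|\ge R$. We shift time so that they are
posed at $t=\tau_0:=R+1$. The solution is then supported in
$\cK=\{|x|\le t-1\}$, and all pointwise estimates below are made in this set.
Put
$$
\tau=\sqrt{t^2-|x|^2},\qquad \theta=\tau/t .
$$
Let $\Sigma_\tau$ be the level set of $\tau$ in $\R^{1+3}$, with the measure
$dx\,dy$. In $\cK$ we have $\tau\le t\le\tau^2$, that is,
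\begin{equation}\label{cone}
\tau^{-1}\le\theta\le1,\qquad t^{-1}\le\theta^2 .
\end{equation}

\subsection{Vector fields}

Let $L_i=x_i\pd_t+t\pd_i$, and let $\Gamma^I$ denote a word of length $|I|$ in
$\pd_0,\pd_1,\pd_2,L_1,L_2$. These fields commute with $P$. We never commute
with $\pd_y$. Using the conormal $\zeta=(1,-x/t,0)$ of $\Sigma_\tau$, write
$$
\pd_\mu=\zeta_\mu\pd_t+\bd_\mu,\qquad
\bd_0=0,\quad\bd_i=t^{-1}L_i,\quad\bd_3=\pd_y,
$$
and set $Dv=(\theta v_t,\bd_1v,\bd_2v,v_y)$. Then $|\pd v|\ls\theta^{-1}|Dv|$.
For a solution $u$, define
$$
D_k=\sum_{|I|\le k}|D\Gamma^Iu|,\qquad
e(\tau)=\|D_{10}\|_{L^2(\Sigma_\tau)},\qquad
m(\tau)=\sup_{\Sigma_\tau}\theta^{-1}D_5 .
$$

Parametrize $\Sigma_\tau$ by $(x,y)$, so that $L_i$ acts as $t\pd_{x_i}$.
Sobolev's inequality on discs of radius $t/2$ gives
$t^2|\phi(x,y)|^2\ls\sum_{|J|\le2}\int|L^J\phi(x',y)|^2dx'$; see
\cite[Lemma 7.6.1]{H}. We integrate in $y$ and use the identities
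$[L_i,\theta\pd_t]=-\theta\bd_i$ and $[L_i,\bd_j]=-(x_j/t)\bd_i$, $j=1,2$, to
obtain at every $(t,x)$
\begin{equation}\label{sob}
\|D_8\|_{L^2(y)}\ls e(\tau)/t .
\end{equation}

\subsection{Null forms}

\begin{lemma}\label{l:null}
If $Q$ is null along the layers, then
\begin{align*}
|Q^{\mu\nu}\pd_\mu v\,\pd_\nu w|&\ls\theta^{-1}|Dv||Dw|,&
|Q^{\mu\nu\lambda}\zeta_\mu\zeta_\nu\pd_\lambda v|&\ls|Dv|,\\
|Q^{\mu\nu\lambda}\pd_\lambda v\,\pd_\mu\pd_\nu w|&\ls\theta^{-1}|Dv||D\pd w|,&
|Q^{\mu\nu\lambda}\pd_\lambda v\,\pd_\mu w\,\pd_\nu w|&\ls\theta^{-2}|Dv||Dw|^2 .
\end{align*}
\end{lemma}

\begin{proof}
The distance from $\zeta$ to $\cC$ is at most $1-|x|/t\le\theta^2$, so
$Q(\zeta,\dots,\zeta)=O(\theta^2)$. The first line follows on substituting
$\pd=\zeta\pd_t+\bd$. The second follows from the first, because
$$
\pd_\mu\pd_\nu w=\zeta_\mu\zeta_\nu w_{tt}+\zeta_\mu\bd_\nu w_t+\bd_\mu\pd_\nu w,
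\qquad
\pd_\mu w\,\pd_\nu w=\zeta_\mu\zeta_\nu w_t^2+O(\theta^{-1}|Dw|^2).
\qedhere
$$
\end{proof}

The property of being null along the layers is unaffected by permuting
indices. It is also stable under commutation. Indeed, applying $L_i$ to one of
the bilinear forms above produces the two Leibniz terms and one further form of
the same type. The polynomial of the new form is the derivative of the old one
along a one-parameter group of boosts, and these boosts preserve $\cC$.

\subsection{Pointwise bounds}

Until the proof of Theorem \ref{t:global}, we assume (H0)--(H2) and consider an
$H^\infty$ solution satisfying
\begin{equation}\label{boot}
e(\tau)\le\eta,\qquad \sup_{\Sigma_\tau}tD_5\le\eta
\qquad(\tau_0\le\tau\le\tau_1),
\end{equation}
where $\eta\le1$ is small. Implied constants do not depend on $\eta$ or
$\tau_1$. By \eqref{cone},
\begin{equation}\label{small}
D_5\le\eta\theta^2 .
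\end{equation}

\begin{lemma}\label{l:point}
Let $F_I:=(P-h^{\mu\nu}(y,\pd u)\pd_\mu\pd_\nu)\Gamma^Iu$. Then
\begin{align}
|P\Gamma^Iu|&\ls\theta^{-1}D_5D_{|I|+1},&&|I|\le9,\label{Pbd}\\
|D\pd\Gamma^Iu|+\theta^{-1}|H\Gamma^Iu|&\ls D_{|I|+1},&&|I|\le9,\label{Hbd}\\
|F_I|&\ls\theta^{-1}D_5D_{10},&&|I|\le10,\label{Fbd}\\
D_7&\ls\theta^{1/2}e(\tau)/t .\label{sup}
\end{align}
\end{lemma}

\begin{proof}
Set $\tilde D_k=D_k+\sum_{|J|<k}|\pd_y^2\Gamma^Ju|$. Every second derivative
other than $\pd_y^2$ contains one of the fields $\Gamma$, so
$|D\pd\Gamma^Ju|\ls\tilde D_{|J|+1}$. Assign the order $|J|$ to
$\pd\Gamma^Ju$, and the order $|J|+1$ to $\pd^2\Gamma^Ju$. A factor of order
$j$ is then $O(\theta^{-1}\tilde D_j)$.

The expression $\Gamma^I\cN$ is a sum of terms of total order at most $|I|+1$.
Each is either a bilinear form covered by Lemma \ref{l:null}, or a product of
three or more factors with a bounded coefficient. Suppose that one factor has
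order at most $k$, that the others have order at most $j\le5$, and that
$\tilde D_j\ls D_j$. Then the term is
\begin{equation}\label{term}
O(\theta^{-1}D_5\tilde D_k).
\end{equation}
For bilinear terms this is Lemma \ref{l:null}. For $r\ge3$ factors it follows
from $\theta^{1-r}D_5^{r-2}\le1$, a consequence of \eqref{small}.

We prove $\tilde D_k\ls D_k$ for $k\le10$ by induction, the case $k=0$ being
trivial. Let $v=\Gamma^Iu$ with $|I|<k$. In each term of $Pv=\Gamma^I\cN$, all
factors but one have order at most $\lfloor k/2\rfloor\le\min\{5,k-1\}$. Hence
$|Pv|\ls\theta^{-1}D_5\tilde D_k\le\eta\theta\tilde D_k$. Next,
$$
\Box v=\theta^2v_{tt}-\sum_i\bd_i\pd_iv+\sum_i\frac{x_i}t\,\bd_iv_t .
$$
For $\alpha\le2$ we have
$|\bd_i\pd_\alpha v|=t^{-1}|L_i\pd_\alpha v|\ls\tau^{-1}D_k\le\theta D_k$, so
$|\Box v|\ls\theta D_k$. Therefore
$$
|Hv|=|Z^{-1}Pv-\Box v|\ls\theta(D_k+\eta\tilde D_k).
$$
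Since $|v_{yy}|\ls|Hv|+|v_y|$, we get $\tilde D_k\ls D_k+\eta\tilde D_k$. For
small $\eta$ this closes the induction, and proves \eqref{Pbd} and \eqref{Hbd}.

In $F_I$ the terms containing $\pd^2\Gamma^Ju$ with $|J|=|I|$ cancel. Every
remaining factor has order at most $10$, and at most one factor in each term
has order greater than $5$. So \eqref{Fbd} follows from \eqref{term}.

Finally, let $v=\Gamma^Iu$ with $|I|\le7$. The $y$-derivatives of $\theta v_t$,
$\bd_iv$ and $Zv_y$ are $\theta\pd_yv_t$, $t^{-1}\pd_yL_iv$ and $-ZHv$. All are
$O(\theta D_8)$. Thus
$\|Dv\|_{L^\infty(y)}^2\ls\theta\|D_8\|_{L^2(y)}^2$, and \eqref{sob} gives
\eqref{sup}.
\end{proof}

\section{Global existence}\label{global}

\begin{proposition}\label{p:energy}
Under \eqref{boot}, for $\tau_0\le\tau\le\tau_1$,
$$
e(\tau)\le Ce(\tau_0)\exp\Big(C\int_{\tau_0}^\tau m(s)\,ds\Big).
$$
\end{proposition}

\begin{proof}
Let $v=\Gamma^Iu$ with $|I|\le10$. Regard $h^{\mu\nu}(y,\pd u)$ as a function
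of $(t,x,y)$, and put
$$
g=Z\operatorname{diag}(1,-1,-1,-1)-h,\qquad
\mathcal J^\mu=g^{\mu\nu}\pd_\nu v\,v_t-\tfrac12\delta_0^\mu\,g(\pd v,\pd v).
$$
A direct computation gives
\begin{align}
\zeta_\mu\mathcal J^\mu&=\tfrac12g(\zeta,\zeta)v_t^2-\tfrac12g(\bd v,\bd v),
\label{flux}\\
\pd_\mu\mathcal J^\mu&=v_t\big(F_I-(\pd_\mu h^{\mu\nu})\pd_\nu v\big)
+\tfrac12(\pd_th)(\pd v,\pd v).\label{div}
\end{align}
By Lemma \ref{l:null} and \eqref{small}, $|h(\zeta,\zeta)|\ls\eta\theta^2$ and
$|h|\ls\eta$. Hence
\begin{equation}\label{space}
g(\zeta,\zeta)=(Z+O(\eta))\theta^2,\qquad
\zeta_\mu\mathcal J^\mu=\tfrac12(Z+O(\eta))|Dv|^2 .
\end{equation}
Furthermore,
\begin{align*}
(\pd_\mu h^{\mu\nu})\pd_\nu v&=(\pd_yh^{3\nu\lambda})\pd_\lambda u\,\pd_\nu v
+h^{\mu\nu\lambda}\pd_\mu\pd_\lambda u\,\pd_\nu v+O(\theta^{-3}D_1^2|Dv|),\\
(\pd_th)(\pd v,\pd v)&=h^{\mu\nu\lambda}\pd_\lambda u_t\,\pd_\mu v\,\pd_\nu v
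+O(\theta^{-4}D_1^2|Dv|^2).
\end{align*}
By (H2), Lemma \ref{l:null}, \eqref{Hbd} and \eqref{small}, these are
$O(\theta^{-1}D_1|Dv|)$ and $O(\theta^{-2}D_1|Dv|^2)$, respectively. With
\eqref{Fbd}, this yields $\theta|\pd_\mu\mathcal J^\mu|\ls m(\tau)D_{10}^2$.

Let $\mathcal E(\tau)$ be the sum over $|I|\le10$ of
$\int_{\Sigma_\tau}\zeta_\mu\mathcal J^\mu\,dx\,dy$. It is comparable to
$e(\tau)^2$. Since $dt\,dx=\theta\,d\tau\,dx$, the divergence theorem gives
$\mathcal E'\ls m\mathcal E$, and we conclude by Gronwall's inequality.
\end{proof}

Estimate \eqref{sup} gives only $m\ls e/\tau$. The next proposition supplies
the additional decay.

\begin{proposition}\label{p:decay}
Assume \eqref{boot}, and put $e_*=\sup_{[\tau_0,\tau_1]}e$ and
$\delta=1/2160$. Then
\begin{equation}\label{gain}
\int_T^{2T}m(\tau)\,d\tau\ls e_*T^{-\delta}
\qquad\text{whenever }[T,2T]\subset[\tau_0,\tau_1].
\end{equation}
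\end{proposition}

\begin{proof}
We use the coordinates $(\tau,p,y)$, where $p=x/\tau\in\R^2$. Then
$\theta=(1+|p|^2)^{-1/2}$, and
$$
L_i=\theta^{-1}\pd_{p_i},\qquad
\pd_\tau=\theta\pd_t+\sum_ip_i\bd_i,\qquad
\Box=\pd_\tau^2+\frac2\tau\pd_\tau-\frac1{\tau^2}(L_1^2+L_2^2-\Omega^2),
$$
with $\Omega=(x_1L_2-x_2L_1)/t$. Recall that $u$ vanishes outside $\cK$. Define
$$
\Phi(\tau,p)=\tau\sum_{|I|\le6}\|\pd_y\Gamma^Iu(\tau,p,\cdot)\|_{L^\infty(y)},
\qquad\Psi(\tau)=\sup_p\Phi(\tau,p).
$$

{\bf A single ray.} Fix $p$ and $|I|\le6$, and let $V(\tau,y)$ be the
restriction of $v=\Gamma^Iu$. Then
$$
V_{\tau\tau}+HV=G:=-\frac2\tau V_\tau
+\frac1{\tau^2}(L_1^2+L_2^2-\Omega^2)v+Z^{-1}Pv .
$$
We have $|V_\tau|\ls\theta^{-1}D_6$. Since $|L_iw|\le t|Dw|$ for any $w$, we
have $|(L_1^2+L_2^2-\Omega^2)v|\ls tD_7$. By \eqref{Pbd} and \eqref{boot},
$|Pv|\ls\tau^{-1}D_7$. Hence \eqref{sob} and \eqref{Hbd} give
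$$
\|(V_\tau,V_y,HV)\|_{L^2(y)}\ls e_*/\tau,\qquad\|G\|_{L^2(y)}\ls e_*/\tau^2 .
$$
By Corollary \ref{c:1d}, uniformly in $p$,
\begin{equation}\label{ray}
\frac1T\int_T^{2T}\Phi(\tau,p)\,d\tau\ls e_*T^{-1/144}.
\end{equation}

{\bf All rays.} By \eqref{sup},
\begin{equation}\label{Phi}
\Phi\ls\theta^{3/2}e_* ,
\end{equation}
so $\Phi\ls e_*/B$ for $|p|\ge B\ge1$. Also
$\tau|\pd_{p_i}\pd_y\Gamma^Iu|\le\tau D_7\ls e_*$ for $|I|\le6$, so $\Phi$ is
Lipschitz in $p$ with constant $O(e_*)$. Choose a $B^{-1}$-net $\{p_l\}$ of
$O(B^4)$ points in the disc $|p|\le B$. Then
$\Psi(\tau)\le\sum_l\Phi(\tau,p_l)+Ce_*/B$. Using \eqref{ray} and taking
$B=T^{1/720}$, we find
\begin{equation}\label{Psi}
\frac1T\int_T^{2T}\Psi\,d\tau\ls e_*T^{-1/720}.
\end{equation}

{\bf All derivatives.} Let $v=\Gamma^Iu$ with $|I|\le5$. The components of
$tDv$ are $\tau v_t$, $L_iv$ and $tv_y$. For the last one, \eqref{Phi} gives
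$$
t|v_y|\le\theta^{-1}\Phi=(\theta^{-3/2}\Phi)^{2/3}\Phi^{1/3}
\ls e_*^{2/3}\Psi^{1/3}.
$$
If $\phi$ is one of the others, then $\|\phi\|_{L^2(y)}\ls e_*$ by \eqref{sob},
and $\|\phi_y\|_{L^\infty(y)}\le\Psi$. The interpolation inequality
$\|\phi\|_{L^\infty}\ls\|\phi\|_{L^2}^{2/3}\|\phi_y\|_{L^\infty}^{1/3}$ gives
the same bound. Thus $\tau m(\tau)\ls e_*^{2/3}\Psi(\tau)^{1/3}$, and
\eqref{gain} follows from \eqref{Psi} and H\"older's inequality.
\end{proof}

\begin{theorem}\label{t:global}
Assume (H0)--(H2), and let $R>0$. There are $\eps_0,C>0$ with the following
property. If $u_0,u_1\in H^\infty(\R^3)$ vanish for $|x|\ge R$ and
$$
\eps:=\|u_0\|_{H^{11}}+\|u_1\|_{H^{10}}\le\eps_0,
$$
then \eqref{eq} has a unique global $H^\infty$ solution with these data, and
for all $t\ge0$,
$$
\|\pd u(t)\|_{L^\infty}+\|\pd^2u(t)\|_{L^\infty}\le C\eps(1+t)^{-3/4},\qquad
\|u_y(t)\|_{L^\infty}\le C\eps(1+t)^{-1}.
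$$
\end{theorem}

\begin{proof}
We shift time as in Section \ref{hyp}. For small $\eps_0$, the local theory
gives a solution for $\tau_0\le t\le4\tau_0^2$. This slab contains
$\Sigma_{\tau_0}\cap\cK$, and on $\Sigma_{\tau_0}$ both quantities in
\eqref{boot} are $O(\eps)$.

Fix $\eta$ so small that the preceding estimates apply, and suppose that
\eqref{boot} holds on $[\tau_0,\tau_1]$. This interval is a union of intervals
$[2^{-j-1}\tau_1,2^{-j}\tau_1]$ and a subinterval of $[\tau_0,2\tau_0]$, on
which $m\le\eta/\tau$. By \eqref{gain}, $\int_{\tau_0}^{\tau_1}m\ls\eta$.
Proposition \ref{p:energy} and \eqref{sup} now give
\begin{equation}\label{closed}
e(\tau)+\sup_{\Sigma_\tau}tD_5\le C\eps\qquad(\tau_0\le\tau\le\tau_1).
\end{equation}
If $C\eps_0\le\eta/2$, this improves \eqref{boot}. Moreover, \eqref{Hbd},
\eqref{sup} and \eqref{cone} give
$$
|\pd u|+|\pd^2u|\ls\theta^{-1}D_1\ls\eps(\tau t)^{-1/2}\le\eps t^{-3/4},
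\qquad |u_y|\ls\eps/t .
$$
By \eqref{space}, the surfaces $\Sigma_\tau\cap\cK$ are uniformly spacelike for
bounded $\tau$. So the solution continues as long as \eqref{boot} holds. Both
quantities in \eqref{boot} are continuous in $\tau$, and therefore
\eqref{closed} holds for all $\tau\ge\tau_0$.
\end{proof}

\begin{remark}
No support condition or weight is imposed in the variable $y$. We have made no
attempt to optimize $\delta$ or the number of derivatives.
\end{remark}

\section{Asymptotic behavior}\label{behavior}

\begin{theorem}\label{t:scatter}
The solution of Theorem \ref{t:global} satisfies
$\|\pd u(t)\|_{L^2(\R^3)}\le C\eps$. Moreover, there is a finite-energy solution
$u^+$ of the linear equation $\rho(u^+_{tt}-\Delta_xu^+)=(au^+_y)_y$ such that
$$
\|\pd(u-u^+)(t)\|_{L^2(\R^3)}\le C\eps^2(1+t)^{-\delta/2}
\qquad\text{for all }t\ge0 .
$$
\end{theorem}

\begin{proof}
We keep the shifted time. Suppose first that $Pw=G$, where $w$ and $G$ are
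supported in $\cK\cap\{\tau\ge\tau_0\}$. Fix $t_1$, and let
$X(s)=\|Dw\|_{L^2(\Sigma_s\cap\{t\le t_1\})}$. Integrating \eqref{div}, with
$h=0$, over $\{\tau\le s,\ t\le t_1\}$ and using \eqref{flux}, we get
$$
X(s)^2+\int_{\{t=t_1,\,\tau\le s\}}|\pd w|^2\,dx\,dy
\ls\int_{\tau_0}^s\|G\|_{L^2(\Sigma_\tau)}X(\tau)\,d\tau .
$$
This bounds $X$ by a multiple of $\int\|G\|_{L^2(\Sigma_\tau)}d\tau$. Taking
$s=t_1$ then gives
\begin{equation}\label{flat}
\sup_t\|\pd w(t)\|_{L^2}\ls\int_{\tau_0}^\infty\|G\|_{L^2(\Sigma_\tau)}d\tau .
\end{equation}

Choose a smooth partition of unity $\sum_{j\ge0}\chi_j(\tau)=1$, with $\chi_0$
supported in $\tau\le2\tau_0$ and $\chi_j$ supported in
$[2^{j-1}\tau_0,2^{j+1}\tau_0]$ for $j\ge1$. Write $u=\sum_jw_j$, where
$Pw_j=\chi_j\cN$, the function $w_0$ carries the data, and the others have zero
data. The local theory gives $\|\pd w_0(t)\|_{L^2}\ls\eps$. By \eqref{Pbd},
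$\|\cN\|_{L^2(\Sigma_\tau)}\ls m(\tau)e(\tau)$. Hence \eqref{gain},
\eqref{closed} and \eqref{flat} give
$$
\sup_t\|\pd w_j(t)\|_{L^2}\ls\eps^22^{-j\delta},\qquad j\ge1 .
$$
Summing proves the first assertion.

For $t\ge t_j:=4^{j+1}\tau_0^2$ the source $\chi_j\cN$ vanishes, by
\eqref{cone}. There $w_j$ coincides with a free solution $w_j^+$, which obeys
the same energy bound. Let $u^+=\sum_jw_j^+$. The local theory also gives
$\|\pd(w_0-w_0^+)(t)\|_{L^2}\ls\eps^2$. Therefore
$$
\|\pd(u-u^+)(t)\|_{L^2}\ls\sum_{j:\,t_j>t}\eps^22^{-j\delta}
\ls\eps^2t^{-\delta/2}.
\qedhere
$$
\end{proof}

\section{Breakdown in the absence of (H1) or (H2)}\label{blowup}

Neither hypothesis can be dropped. We show this by the familiar method of
exponential test functions, in the form used for elastodynamics by Jin and Zhou
\cite{JZ}. The differential inequality to which it leads was studied by Li and
Zhou \cite{LZ}.

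\begin{theorem}\label{t:blowup}
Let $\rho$, $a$, $b$ be smooth and positive, with a common period, and let
$\cN=\pd_j(b(y)(\pd_ju)^2)$, with no summation. Suppose that either
\begin{itemize}
\item[(i)] $j=3$ and $\rho a$ is constant, or
\item[(ii)] $j=1$.
\end{itemize}
If $u_0=0$, and $u_1\in C_c^\infty(\R^3)$ is nonpositive and not identically
zero, then \eqref{eq} has no $C^2$ solution on $[0,\infty)\times\R^3$.
\end{theorem}

\begin{proof}
The change of variables of Section \ref{prelim} gives
$Pu=\pd_j(\beta(y)(\pd_ju)^2)$ with $\beta$ positive and periodic. In both
cases $Z$ is independent of $x_j$. A global solution is supported in a ball
$B_t\subset\R^3$ of radius $R+t$. Set
$$
G(t)=-\int Ze^{x_j-t}u\,dx\,dy=\int Ze^{x_j-t}\pd_ju\,dx\,dy .
$$
Integration by parts gives $G''+2G'=\int e^{x_j-t}\beta(\pd_ju)^2dx\,dy$. Since
$\int_{B_t}e^{x_j-t}dx\,dy\ls1+t$, Cauchy--Schwarz yields
$$
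G''+2G'\ge\frac{cG^2}{1+t},\qquad G(0)=0,\quad G'(0)>0,
$$
for some $c>0$. In particular, $G$ and $G'$ are positive for $t>0$.

Let $Y'=\alpha Y^{3/2}/(1+t)$ with $Y(1)=G(1)$. For every $\alpha>0$, $Y$ blows
up in finite time. For small $\alpha$ we have $Y'(1)<G'(1)$ and, for $t\ge1$,
$$
Y''+2Y'\le\Big(\tfrac32\alpha^2+2\alpha G(1)^{-1/2}\Big)\frac{Y^2}{1+t}
\le\frac{cY^2}{1+t}.
$$
Hence $e^{2t}(G-Y)'$ is nondecreasing as long as $G\ge Y$, and so $G\ge Y$
persists. This is a contradiction.
\end{proof}

\begin{corollary}\label{c:iff}
Let $\rho$, $a$, $b$ be smooth and positive, with a common period, and let
$R>0$. Equation \eqref{model} has global smooth solutions for all smooth data
supported in the ball of radius $R$ and sufficiently small in
$H^{11}\times H^{10}$ if and only if $\rho a$ is nonconstant.
\end{corollary}

\begin{proof}
Combine Example \ref{ex}, Theorem \ref{t:global} and Theorem
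\ref{t:blowup}(i).
\end{proof}

\section{Discussion and open problems}\label{discussion}

Corollary \ref{c:iff} shows that an arbitrarily small periodic change of the
density removes the small-data breakdown of \eqref{model}. The threshold
$\eps_0$ of course depends on the medium, through the constant in Lemma
\ref{l:convex}. The effect is invisible to leading-order homogenization, which
formally replaces \eqref{model} by a genuinely nonlinear equation with constant
coefficients.

The directions parallel to the layers are exceptional for a simple reason.
Functions independent of $y$ solve the linear equation exactly when they solve
the free two-dimensional wave equation, so these waves feel no band dispersion.
Theorem \ref{t:blowup}(ii) confirms that some condition is needed in those
directions. We do not claim that (H2), which is imposed at each $y$ separately,
is the weakest possible one.

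When the speed along the layers varies, the computations of \cite{KQ} indicate
that waves parallel to the layers disperse as well. One may then hope for
global existence with no null condition at all. Our proof does not extend to
that case, since the boosts $L_i$ no longer commute with the equation. The same
obstacle arises for media periodic in two or three directions.

Finally, the media of \cite{LY,KL} are piecewise constant. Our argument
commutes only with fields tangent to the layers, which suggests that it could
be adapted to interfaces. That would require a local theory for the nonlinear
transmission problem, and we have not carried it out.

\begin{thebibliography}{KWYY}

\bibitem[B]{B} G. Borg, \emph{Eine Umkehrung der Sturm--Liouvilleschen
Eigenwertaufgabe}, Acta Math. 78 (1946), 1--96.

\bibitem[Ch1]{Ch1} D. Christodoulou, \emph{Global solutions of nonlinear
hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986),
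267--282.

\bibitem[Ch2]{Ch2} D. Christodoulou, \emph{The formation of shocks in
3-dimensional fluids}, European Mathematical Society, Z\"urich (2007).

\bibitem[Cu]{Cu} S. Cuccagna, \emph{On dispersion for Klein Gordon equation
with periodic potential in 1D}, arXiv:0711.4190.

\bibitem[DW]{DW} W. Dai and C. Wang, \emph{Global existence for quasilinear
wave equations on hyperbolic space}, arXiv:2607.16063.

\bibitem[E]{E} M.S.P. Eastham, \emph{The spectral theory of periodic
differential equations}, Scottish Academic Press, Edinburgh (1973).

\bibitem[H]{H} L. H\"ormander, \emph{Lectures on nonlinear hyperbolic
differential equations}, Springer, Berlin (1997).

\bibitem[HTY1]{HTY1} F. Hou, F. Tao and H. Yin, \emph{The partial null
conditions and global smooth solutions of the nonlinear wave equations on
$\R^d\times\mathbb T$ with $d=2,3$}, arXiv:2302.10385.

\bibitem[HTY2]{HTY2} F. Hou, F. Tao and H. Yin, \emph{Global existence and
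scattering of small data smooth solutions to quasilinear wave systems on
$\R^2\times\mathbb T$, II}, arXiv:2412.07463.

\bibitem[HS]{HS} C. Huneau and A. Stingo, \emph{Global well-posedness for a
system of quasilinear wave equations on a product space}, arXiv:2110.13982.

\bibitem[JZ]{JZ} Z. Jin and Y. Zhou, \emph{Formation of finite-time
singularities for nonlinear elastodynamics with small initial disturbances},
arXiv:1904.01796.

\bibitem[J]{J} F. John, \emph{Blow-up for quasilinear wave equations in three
space dimensions}, Comm. Pure Appl. Math. 34 (1981), 29--51.

\bibitem[KL]{KL} D.I. Ketcheson and R.J. LeVeque, \emph{Shock dynamics in
layered periodic media}, Commun. Math. Sci. 10 (2012), 859--874.

\bibitem[KQ]{KQ} D.I. Ketcheson and M. Quezada de Luna, \emph{Effective
Rankine--Hugoniot conditions for shock waves in periodic media},
arXiv:1909.04937.

\bibitem[K1]{K1} S. Klainerman, \emph{Global existence of small amplitude
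solutions to nonlinear Klein--Gordon equations in four space-time dimensions},
Comm. Pure Appl. Math. 38 (1985), 631--641.

\bibitem[K2]{K2} S. Klainerman, \emph{The null condition and global existence
to nonlinear wave equations}, Lectures in Appl. Math. 23, Amer. Math. Soc.
(1986), 293--326.

\bibitem[KWYY]{KWYY} S. Klainerman, Q. Wang, S. Yang and P. Yu,
\emph{Inevitable shock formation for 3-D compressible Euler flows},
arXiv:2608.09843.

\bibitem[Ko]{Ko} E. Korotyaev, \emph{The propagation of the waves in periodic
media at large time}, Asymptotic Anal. 15 (1997), 1--24.

\bibitem[LM]{LM} P.G. LeFloch and Y. Ma, \emph{The hyperboloidal foliation
method}, World Scientific (2014).

\bibitem[LY]{LY} R.J. LeVeque and D.H. Yong, \emph{Solitary waves in layered
nonlinear media}, SIAM J. Appl. Math. 63 (2003), 1539--1560.

\bibitem[LZ]{LZ} T.-T. Li and Y. Zhou, \emph{Breakdown of solutions to
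$\Box u+u_t=|u|^{1+\alpha}$}, Discrete Contin. Dyn. Syst. 1 (1995), 503--520.

\bibitem[M]{M} A. Majda, \emph{Compressible fluid flow and systems of
conservation laws in several space variables}, Springer, New York (1984).

\bibitem[MO]{MO} V.A. Marchenko and I.V. Ostrovskii, \emph{A characterization
of the spectrum of the Hill operator}, Mat. Sb. 97 (1975), 540--606.

\bibitem[MSS]{MSS} J. Metcalfe, C.D. Sogge and A. Stewart, \emph{Nonlinear
hyperbolic equations in infinite homogeneous waveguides}, arXiv:math/0411513.

\bibitem[OZ]{OZ} M. Oh and K. Zumbrun, \emph{Stability and asymptotic behavior
of periodic traveling wave solutions of viscous conservation laws in several
dimensions}, Arch. Ration. Mech. Anal. 196 (2010), 1--20.

\bibitem[QK]{QK} M. Quezada de Luna and D.I. Ketcheson, \emph{Numerical
simulation of cylindrical solitary waves in periodic media}, arXiv:1209.5164.

\bibitem[SS]{SS} F. Santosa and W.W. Symes, \emph{A dispersive effective medium
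for wave propagation in periodic composites}, SIAM J. Appl. Math. 51 (1991),
984--1005.

\bibitem[Si]{Si} T.C. Sideris, \emph{Formation of singularities in
three-dimensional compressible fluids}, Comm. Math. Phys. 101 (1985), 475--485.

\bibitem[SW]{SW} G. Simpson and M.I. Weinstein, \emph{Coherent structures and
carrier shocks in the nonlinear periodic Maxwell equations}, arXiv:1009.3675.

\bibitem[St]{St} E.M. Stein, \emph{Harmonic analysis: real-variable methods,
orthogonality, and oscillatory integrals}, Princeton University Press (1993).

\end{thebibliography}

\end{document}
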